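# Quasirandom constraints and Frege lower bounds without switching lemmas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a system of constraints is hard for bounded depth Frege proofs as soon as each constraint, taken alone, is quasirandom. More specifically:

1. If every constraint involves a bounded number of blocks of variables and has discrepancy at most $2^{-n}$, then depth $d$ Frege refutations have size $\exp(n^{\Omega(1/d)})$. This holds for every constraint hypergraph and every local encoding, even with all instances of the pigeonhole principle as axioms.
2. The same bound follows for the weak rank principle over $\mathbb F_2$ with any number of rows, for functionally encoded generators of any polynomial stretch, and for random bilinear equations.

The proof uses no restrictions. Each gate of the refutation is instead evaluated by a majority vote over noisy copies of its inputs.

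**Contents.** 1. Introduction. 2. Preliminaries. 3. Upper bound on sensitivity. 4. Expanding families. 5. Lower bound. A. Proofs from Section 4.

## 1 Introduction

The usual way to show that a formula has no short refutation of small depth is to restrict its variables. One looks for a restriction that turns every line of the refutation into a shallow decision tree, and turns the formula into a smaller copy of itself. This gave lower bounds for the pigeonhole principle [Ajt88, PBI93, KPW95, Hås23] and for Tseitin formulas [Ben02, PRST16].

The switching lemma of [PRST16] passes through $t$-clipped decision trees. Mehta [Meh17] proved that its loss of $2^t$ is unavoidable for such trees, and left open whether a direct treatment of DNFs yields exponential Frege lower bounds. Exponential bounds for Tseitin formulas were later obtained in [Hås21, HR22, GIRS23], and a recent preprint [Pre26] obtains them with modular gates as well.

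These arguments are fitted to particular counting principles. For resolution there is a general criterion, expansion, which applies to structured and random formulas alike [BW01]. We give a general criterion for bounded depth Frege.

#### Our results

A *constraint system* of arity $r$ has blocks $z_1,\dots,z_m$ ranging over a finite set $\Sigma$, and constraints $f_e(z_e)=1$. The scopes $e$ are distinct nonempty subsets of $[m]$ of size at most $r$, and $f_e:\Sigma^e\to\{-1,1\}$. The *discrepancy* of $f_e$ is
$$\max\Big|\mathbb E_z\, f_e(z)\prod_{u\in e}g_u(z)\Big|,$$
where $z$ is uniform and each $g_u:\Sigma^e\to[-1,1]$ does not depend on $z_u$. For $|e|=2$ this is at most the operator norm of the matrix $f_e$ divided by $|\Sigma|$.

A CNF is a *local encoding* of the system if two conditions hold.

- Each variable stands for a Boolean function of at most $r$ blocks.
- For each clause there is a set $I$ of at most $r$ blocks, containing the blocks of its variables, such that the constraints with scope inside $I$ imply the clause.

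For example, one may compute each constraint by an arbitrary circuit and introduce a variable for each gate. One may even introduce a variable for every function of $r$ blocks.

**Theorem 1.** *For every $r$ there is $c_r>0$ such that the following holds for all large $n$ and all $1\le d\le c_r\log n/\log\log n$. Suppose that every constraint of a system of arity $r$ has discrepancy at most $2^{-n}$. Then every depth $d$ Frege refutation of any local encoding of the system has size at least*
$$2^{\,n^{c_r/d}}.$$
*This remains true if all substitution instances of the pigeonhole principle are allowed as axioms.*

Nothing is assumed about the number of blocks or the arrangement of the scopes. In particular, the system may be so overdetermined that no assignment satisfies 51% of its constraints. The pigeonhole and Tseitin formulas, in contrast, can be satisfied up to one constraint.

The proof gives each gate of the refutation a random truth value, namely a majority vote of the OR of its inputs over slightly resampled assignments. Two things must be shown. First, these values have consistent joint distributions, although no assignment exists. Second, the vote almost always agrees with the true OR.

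Several ingredients come from elsewhere. Partial assignments are stored in an adaptation of Zhandry's compressed oracle [Zha19]. The condition we impose on them is a form of local spectral expansion [DK17, GLL22]. Conjugating by an exponential weight is the method of Combes and Thomas [CT73]. Section 3 is an analogue, for Sherali–Adams local distributions [SA90], of known bounds on the sensitivity of small depth circuits [Bop97, GSTW16]. The search for a first false line is as in [PB95].

#### Implications for proof complexity

The *weak rank principle* says that $XY=B$ has no solution when $X$ is $m\times n$, $Y$ is $n\times m$, and $B$ has rank much larger than $n$. Garlík, Gryaznov, Ren and Tzameret [GGRT26] study it as an algebraic form of the weak pigeonhole principle, and prove lower bounds for polynomial calculus and Sherali–Adams. The weak pigeonhole principle has quasipolynomial constant depth proofs [PWW88]. The rank principle does not, even when the full pigeonhole principle is granted.

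**Corollary 2.** *Let $m$ and $B\in\mathbb F_2^{m\times m}$ be arbitrary, and take the rows of $X$ and the columns of $Y$ as blocks. Every local encoding of $XY=B$ requires depth $d$ refutations of size $\exp(n^{\Omega(1/d)})$, even with pigeonhole axioms.*

This covers the 4-CNF with $O(m^2n)$ clauses that has a variable for every partial sum of every inner product.

A *proof complexity generator* [ABRW04, Kra01] is a map for which it is hard to prove, of any string, that it lies outside the range. The *functional encoding* of [ABRW04] has a variable for every function of the inputs of any one output bit.

**Corollary 3.** *Fix $r\ge2$. Map $z_1,\dots,z_m\in\mathbb F_2^n$ to the $\binom mr$ bits $\sum_{k\le n}\prod_{u\in e}z_{u,k}$, where $|e|=r$. For every string $b$, the functional encoding of "$b$ is in the range" requires depth $d$ refutations of size $\exp(n^{\Omega_r(1/d)})$.*

We also obtain average case bounds. The second concerns proving that a graph is Ramsey, a problem studied for resolution in [LPRT17].

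**Corollary 4.** *With probability $1-o(1)$, each of the following systems is unsatisfiable, and all its local encodings require depth $d$ refutations of size $\exp(n^{\Omega(1/d)})$.*

1. *The equations $z_u^{T}A_{uv}z_v=b_{uv}$ for $1\le u<v\le 4n$, where $z_u\in\mathbb F_2^n$, and the matrices $A_{uv}$ and bits $b_{uv}$ are uniform and independent.*
2. *The statement that $z_1,\dots,z_{3n}$ form a clique in a graph on $\{0,1\}^n$ whose edges are unbiased and $9n^2$-wise independent.*

The first system has local encodings of polynomial size. So does the second, when the graph is given by a random polynomial over $\mathbb F_{2^{2n}}$.

We do not settle the problem of uniformly random 3-CNFs, since a clause of constant width has constant discrepancy. See [Car26, Con26] for recent work on random CNFs at small depth.

Section 3 proves the sensitivity bound, and identifies the properties of a local distribution that it needs. Section 4 defines the objects that supply them. Section 5 constructs the distribution and proves Theorem 1 and its corollaries.

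## 2 Preliminaries

### 2.1 Frege proofs

Fix a Frege system, that is, a finite set of sound rules, over $\vee$, $\neg$ and the constant $0$. A refutation of a CNF derives $0$ from its clauses. Lines may be reused, and size is the number of symbols. The depth of a formula is the largest number of nested disjunctions after adjacent disjunctions are merged. A *pigeonhole axiom* is a line
$$\bigvee_{i\le k+1}\neg\bigvee_{j\le k}P_{ij}\ \vee\bigvee_{j\le k,\ i'<i}\neg(\neg P_{i'j}\vee\neg P_{ij}),$$
where the $P_{ij}$ are arbitrary formulas.

### 2.2 Parameters

Logarithms are to base 2. Let $c=1/1200$, let $K$ be sufficiently large, and assume
$$1\le r\le\sqrt K,\qquad 1\le d\le c\log K/\log\log K.$$
Put
$$M=K^{c/d},\qquad S=2^M,\qquad p=\lceil M^4\rceil,\qquad B_\ell=p(16p^2)^\ell,$$
$$N=4B_{d+1}+1,\qquad Q=N^4,\qquad t=\frac1{rN}.$$
Then $M\ge\log K\ge d$, so $S\ge K$. Also $N\le M^{23d}\le K^{1/50}$.

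### 2.3 Circuits and local distributions

An *atom* is a Boolean function of a specified set of at most $r$ blocks. A *node* is an atom or an OR gate with two inputs, and a *literal* is a node or its negation.

The *tree over* a list of between 2 and $S$ literals is a balanced binary tree of OR gates with these literals as its leaves, in order. Atoms have *level* 0. The gates of a tree have level one more than the largest level of its leaves. A *circuit* is a finite collection of atoms and trees with all levels at most $d+1$.

Atoms have *height* 0, and a gate has height one more than the larger height of its inputs. All heights are at most $(d+1)(M+1)\le4M^2$.

Let $\Gamma$ be the $\mathbb F_2$-vector space with basis $e_1,e_2,\dots$. Its elements will name copies of a block. A *position* is a vector $w=(w_0,w_1,\dots,w_m)\in\Gamma^{m+1}$, which selects copy $w_u$ of block $u$. The coordinate $w_0$ only serves to keep positions distinct.

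Let $U_1,U_2,\dots\subseteq[m]$ be independent random sets, each containing every block independently with probability $t$. The *shift* $v_i$ is the position equal to $e_i$ on $U_i\cup\{0\}$ and to $0$ elsewhere.

We introduce a Boolean variable $h(w)$ for each node $h$ and position $w$. For a gate $g$, let $\hat g(w)$ be the OR of its two input literals at $w$.

A *local distribution* assigns a probability distribution to every set of at most $Q$ variables, consistently under taking marginals. It gives a probability to every event decided by a decision tree of depth at most $Q$. The usual rules of probability apply to events that one such tree decides together.

We often use the following union bound. Suppose a decision tree of depth at most $Q$ either fails, or outputs an index $j$ after verifying an event $E_j$. Then it succeeds with probability at most $\sum_j\Pr[E_j]$, however many indices there are. Probabilities involving shifts are also averaged over the sets $U_i$.

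## 3 Upper bound on sensitivity

**Definition 5** *(Smooth distributions).* A local distribution is *smooth* if the following hold.

- **(D1)** It is invariant under adding a fixed position to all positions, and under permuting the basis of $\Gamma$.
- **(D2)** If $f$ is an atom and $w$ vanishes on its blocks, then $\Pr[f(w)\ne f(0)]\le2^{-N}$.
- **(D3)** For every gate $g$,
$$\Pr[g(0)\ne\hat g(0)]\le\Pr\big[\hat g(v_i)\ne\hat g(0)\text{ for more than }N/4\text{ indices }i\le N\big]+2^{-p}.$$

A gate $g$ is *faulty at $w$* if $g(w)\neq\hat g(w)$. A node or literal $h$ of level $\ell$ is *unstable at $w$* if $h(w+v_i)\ne h(w)$ for more than $B_\ell$ indices $i\le N$. By (D1), the probabilities of these events do not depend on $w$, even when $w$ is a sum of shifts.

**Theorem 6.** *Under a smooth distribution, each gate is faulty at $0$ with probability at most $S^{-100}$.*

We prove by induction that for a node of height $h$, the probabilities of being faulty and of being unstable are both at most
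$$\varepsilon_h=S^{2h}2^{1-p}.$$

Consider first an atom. The probability that more than $p$ of $U_1,\dots,U_N$ meet its blocks is at most $\binom N{p+1}(rt)^{p+1}\le2^{-p}$. By (D2), it is unstable with probability at most $2^{-p}+N2^{-N}\le\varepsilon_0$.

Now let $g$ have height $h$ and level $\ell$. Let $T_1,T_2,\dots$ be the leaves below $g$ in its tree, from left to right. Write
$$\varepsilon=\varepsilon_{h-1},\qquad B=B_{\ell-1},\qquad\Delta=4pB,\qquad\delta=2N^2S\varepsilon.$$
Note that $B_\ell=4p\Delta=\Delta^2/B$.

### 3.1 Recurrence for the pointer

Define the *pointer* $J(w)$ to be $\infty$ if $\hat g(w)=0$. Otherwise walk down from $g$, moving to the left input if it is true at $w$ and to the right input if not. Then $J(w)$ is the index of the leaf reached.

Let $W=\{0,v_1,\dots,v_N\}$. Compute $J$ on $W+W$. For each finite $j\in J(W)$ and each $w\in W+W$, query at $w$ all nodes on the path from $g$ to $T_j$ and the inputs of the gates of the tree on this path. This takes $O(N^3M)\le Q/2$ queries.

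Call the outcome *clean* if no gate of the tree strictly below $g$ on these paths is faulty at a position of $W+W$, and none of these leaves $T_j$ is unstable at a position of $W$. By the union bound, the outcome is clean except with probability $\delta$. A clean outcome has two properties.

- **(a)** If $w\in W$ and $J(w)<\infty$, then $T_{J(w)}(w)=1$.
- **(b)** If $j\in J(W)$ is finite, $w\in W+W$, and $T_j(w)=1$, then $J(w)\le j$.

For (a), the walk only visits true literals. For (b), all nodes below $g$ on the path to $T_j$ are true, so the walk can leave this path only to the left.

Define
$$\gamma(k)=\Pr\big[J(v_i)<J(0)\text{ for at least }k\text{ indices }i\le N\big].$$

**Lemma 7.** *For $4\Delta\le k\le B_\ell$, we have $\gamma(k)\le\frac12\gamma(k-4\Delta)+2\delta$.*

*Proof.* Let $E_i$ be the event that

- $J(v_i)$ is finite and $T_{J(v_i)}(v_i)\ne T_{J(v_i)}(0)$, and
- $J(v_i+v_{i'})<J(v_i)$ for at least $k-4\Delta$ indices $i'\in[N]\setminus\{i\}$.

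Suppose that the outcome is clean and that at least $k$ indices satisfy $J(v_i)<J(0)$. We claim that at least $\Delta/2$ of the events $E_i$ hold.

Choose $k$ such indices and sort them by $J(v_i)$. Call the last $\Delta$ of them *candidates*. For a chosen $i$, the leaf $T_{J(v_i)}$ is true at $v_i$ by (a) and false at $0$ by (b). It is not unstable at $0$, so at most $B$ chosen indices share any one value of $J$. Hence for each candidate $i$, at least $k-\Delta-B$ chosen indices $i'$ have $J(v_{i'})<J(v_i)$.

Say that $i$ *kills* a chosen index $i'$ if $T_{J(v_{i'})}(v_{i'}+v_i)=0$. This leaf is true and not unstable at $v_{i'}$, so each $i'$ is killed at most $B$ times. There are at most $kB\le\Delta^2$ kills in total. Therefore at least $\Delta/2$ candidates kill at most $2\Delta$ indices each. If $i$ does not kill $i'$, then (b) gives $J(v_i+v_{i'})\le J(v_{i'})$. Since $B\le\Delta$, the claim follows.

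By symmetry among the shifts,
$$\gamma(k)\le\delta+\frac{2N}{\Delta}\Pr[E_N].\tag{1}$$

Let $A$ be the event that $J(0)$ is finite and $J(v_{i'})<J(0)$ for at least $k-4\Delta$ indices $i'<N$. Translating all positions by $v_N$ gives
$$\Pr[E_N]=\Pr\big[A\text{ and }T_{J(0)}(v_N)\ne T_{J(0)}(0)\big].$$
The event $A$ does not involve $v_N$. So we may replace $v_N$ by any of $v_N,\dots,v_{2N-1}$ and take the average. Except with probability $S\varepsilon$, at most $B$ of these $N$ shifts change $T_{J(0)}$. Thus
$$\Pr[E_N]\le\frac BN\,\gamma(k-4\Delta)+S\varepsilon.$$
Substitute this in (1), and use $2B/\Delta\le1/2$ and $2NS\varepsilon\le\delta$. ∎

### 3.2 Upper bound on the error

Applying Lemma 7 $p$ times gives $\gamma(B_\ell)\le2^{-p}+4\delta$.

On a clean outcome with $\hat g(0)=1$, at most $B$ shifts change $\hat g$, because $T_{J(0)}$ stays true under all the others. If $\hat g(0)=0$, the shifts that change $\hat g$ are exactly those that decrease $J$. So more than $B_\ell$ shifts change $\hat g$ with probability at most $2^{-p}+5\delta\le6\delta$.

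Since $B_\ell<N/4$, property (D3) shows that $g$ is faulty with probability at most $7\delta$. If $g$ is not faulty at any position of $W$, then $g=\hat g$ on $W$. Hence $g$ is unstable with probability at most
$$6\delta+7(N+1)\delta\le20N^3S\varepsilon\le S^2\varepsilon.$$
This completes the induction. Finally, $\varepsilon_h\le2^{8M^3+1-M^4}\le S^{-100}$ for $h\le4M^2$, which proves Theorem 6. ∎

### 3.3 Observations from the upper bound

The error grows by a factor of $S^2$ at each height, and this factor does not depend on $p$. This is why we can afford to split every large disjunction into a binary tree.

Property (D3) would hold if $g(0)$ were defined as the majority of $\hat g(v_1),\dots,\hat g(v_N)$. Unfolding this definition down to the atoms, however, involves far more blocks than can be assigned consistently. The next section avoids the unfolding. Each gate becomes an operator on partial assignments, and averaging over the shifts forces this operator to add few blocks.

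## 4 Expanding families

### 4.1 Expanding families

A *site* is a pair $(u,x)\in[m]\times\Gamma$, thought of as copy $x$ of block $u$. The sites $(u,0)$ are the *home sites*. A *table* is a finite partial map from sites to $\Sigma$. Sites outside its domain are *free*.

**Definition 8** *(Expanding family).* A nonempty family $\mathcal X$ of tables of size at most $K$ is *$K$-expanding* if the following hold.

1. It is closed under restriction, and under permutations of the sites that preserve each block.
2. For $\alpha\in\mathcal X$ with $|\alpha|<K$ and a free site $s$, the set $L_s(\alpha)=\{a:\alpha\cup\{s\mapsto a\}\in\mathcal X\}$ is nonempty.
3. Let $\alpha\in\mathcal X$ with $|\alpha|\le K-2$, and let $s\ne s'$ be free. Join $a\in L=L_s(\alpha)$ to $b\in L'=L_{s'}(\alpha)$ if $\alpha\cup\{s\mapsto a,s'\mapsto b\}\in\mathcal X$. The matrix with entries $1/\sqrt{\deg a\,\deg b}$ on edges and $0$ elsewhere is within $2^{-K}$, in operator norm, of the constant matrix $1/\sqrt{|L||L'|}$.

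A table *respects* a constraint system if it satisfies $f_e=1$ on every set of sites in its domain that consists of one copy of each block of $e$, for every scope $e$.

**Lemma 9.** *Suppose that a system of arity $r$ has at most $2^K$ blocks, and that all its constraints have discrepancy at most $2^{-60K^{r+1}}$. Then there is a $K$-expanding family of tables that respect it.*

The proof is in Appendix A.

### 4.2 Properties of expanding families

Fix a $K$-expanding family $\mathcal X$. We work in the Hilbert space with orthonormal basis $\mathcal X$. Let $\Omega$ be the empty table, and let $D$ be the diagonal operator that multiplies each table by its size. Put
$$\lambda=\tfrac14\sqrt{t/K},\qquad\nu=\exp(-K^{1/5}).$$
Then $\lambda K\ge K^{0.24}/4$ and $\lambda r\le K^{-1/4}$. For an operator $A$, define
$$\|A\|_*=\max\big(\|A\|,\ \|e^{\lambda D}Ae^{-\lambda D}\|\big),\qquad |A|=\|Ae^{-\lambda D}\|.$$
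The first norm is bounded when $A$ rarely adds many sites. The second discounts what $A$ does to large tables. Directly from the definitions,
$$\|AA'\|_*\le\|A\|_*\|A'\|_*,\qquad|A'AA''|\le\|A'\|_*\,|A|\,\|A''\|_*,\qquad\|A\Omega\|\le|A|.\tag{2}$$

#### Opening a site

For $\alpha\in\mathcal X$ with $|\alpha|<K$ and $s$ free, let $\alpha^s$ be the normalized sum of the extensions of $\alpha$ to $s$ in $\mathcal X$. Let $C_s$ exchange $\alpha$ and $\alpha^s$ for every such $\alpha$, and fix the orthogonal complement of these vectors. It is a unitary involution that changes only the site $s$, so $\|C_s\|_*\le e^\lambda$.

**Lemma 10.** *For all sites $s$ and $s'$, we have $|[C_s,C_{s'}]|\le\nu/K^2$.*

*Proof.* Let $s\ne s'$. The operators $C_s$, $C_{s'}$ and $D$ preserve the restriction $\alpha$ of a table to the other sites, so we may fix $\alpha$. If $|\alpha|\ge K-1$, the weight $e^{-\lambda D}$ gives the bound $2e^{-\lambda(K-1)}$, which suffices.

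Otherwise write $C_s=1-2P$ and $C_{s'}=1-2P'$. The range of $P$ has the orthonormal basis $(\beta-\beta^s)/\sqrt2$, where $\beta$ is $\alpha$ or an extension of $\alpha$ to $s'$. The range of $P'$ has the analogous basis. The matrix of inner products between the two bases is
$$\frac12\begin{pmatrix}1&-y^{T}\\-x&G\end{pmatrix},$$
where $x$ and $y$ are the constant unit vectors on $L$ and $L'$, and $G$ is the matrix in Definition 8.

Replacing $G$ by $xy^T$ gives a matrix of rank one and norm one. So every singular value $\sigma\in[0,1]$ is within $2^{-K-1}$ of $0$ or $1$. Therefore
$$\|[P,P']\|^2=\|PP'(1-P)\|^2=\|PP'P-(PP'P)^2\|=\max_\sigma\sigma^2(1-\sigma^2)\le2^{-K}.$$
The commutator of $C_s$ and $C_{s'}$ thus has norm at most $4\cdot2^{-K/2}$. ∎

#### Atoms

For an atom $f$, let $V_f$ be the product, in a fixed order, of the operators $C_s$ over the home sites of its blocks. Let $\Pi_f$ project onto the tables that assign all these sites and make $f$ true on them. Define the projection
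$$X_f=V_f^*\,\Pi_f\,V_f.$$

For a position $w$, let $\tau_w$ be the unitary that moves each site $(u,x)$ to $(u,x+w_u)$. For any operator $A$ write $A(w)=\tau_wA\tau_w$. Since $\tau_w$ commutes with $D$, this preserves both norms.

**Lemma 11.** *We have $\|X_f\|_*\le2$ and $\|1-X_f\|_*\le2$. Moreover:*

1. *If $V$ is a product of the $C_s$ over at most $2r$ distinct sites that include those of $X_f(w)$, then $|X_f(w)-V^*\Pi_f(w)V|=O(\nu/K)$.*
2. *For all atoms $f,f'$ and positions $w,w'$, we have $|[X_f(w),X_{f'}(w')]|\le\nu$.*

*Proof.* A product of $O(r)$ operators $C_s$ and diagonal projections has $\|\cdot\|_*\le e^{O(\lambda r)}\le2$. This gives the first claim.

For item 1, at most $4r^2\le4K$ transpositions turn $V$ into $V'V_f(w)$, where $V'$ involves only the other sites. By (2) and Lemma 10, each transposition in $V$ or in $V^*$ costs $O(\nu/K^2)$. The unitary $V'$ commutes with $\Pi_f(w)$, so it cancels.

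For item 2, use the same $V$ for both atoms. The two diagonal projections commute. ∎

#### Smoothing

Call a bounded operator a *home operator* if it satisfies two conditions.

- Its entry at $(\alpha,\beta)$ is zero unless $\alpha$ and $\beta$ agree outside the home sites.
- It commutes with every permutation of sites that preserves blocks and fixes the home sites.

Home operators form a norm-closed algebra that contains every $X_f$.

Let $A$ be a home operator and let $U\subseteq[m]$. Let $v$ be equal to $e_i$ on $U$ and to $0$ on the other blocks. Suppose that no site $(u,e_i)$ is used by $\alpha$ or $\beta$. Then $\tau_v$ moves no site of $\alpha$ or $\beta$ in a block of $U$ to a home site. By the second condition, the entry $\langle\alpha,A(v)\beta\rangle$ is the same for all such $i$.

These entries define an operator $A_U$, which is the weak limit of $A(v)$ as $i\to\infty$. It has norm at most $\|A\|$. By the two conditions it is again a home operator, and it changes no site in a block of $U$. Define
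$$\mathcal T(A)=\mathbb E_U\,A_U,$$
where $U$ contains each block independently with probability $t$.

The next lemma is the reason the construction can be iterated. It assumes nothing about $\|A\|_*$.

**Lemma 12.** *If $A$ is a home operator with $\|A\|\le1$, then $\|\mathcal T(A)\|\le1$ and $\|\mathcal T(A)\|_*\le2$.*

*Proof.* The first bound is clear. Let $Z_U$ be the diagonal operator whose value on $\alpha$ is
$$Z_U(\alpha)=\sum_{u:\ (u,0)\in\operatorname{dom}\alpha}\Big(1-\frac{\mathbf 1[u\in U]}t\Big).$$
The operator $D-Z_U$ depends only on sites that $A_U$ does not change. Hence
$$e^{\lambda D}A_Ue^{-\lambda D}=e^{\lambda Z_U}A_Ue^{-\lambda Z_U}.$$

For fixed $\alpha$, the value $Z_U(\alpha)$ is a sum of at most $K$ independent variables of mean zero. Each has absolute value and variance at most $1/t$. Since $2\lambda\le t$ and $e^x\le1+x+x^2$ for $|x|\le1$,
$$\mathbb E_U\,e^{\pm2\lambda Z_U(\alpha)}\le e^{4\lambda^2K/t}=e^{1/4}.$$
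For unit vectors $\psi$ and $\phi$, Cauchy–Schwarz now gives
$$\big|\langle\psi,e^{\lambda D}\mathcal T(A)e^{-\lambda D}\phi\rangle\big|\le\big(\mathbb E\|e^{\lambda Z_U}\psi\|^2\big)^{1/2}\big(\mathbb E\|e^{-\lambda Z_U}\phi\|^2\big)^{1/2}\le e^{1/4}.\qquad∎$$

## 5 Lower bound

We prove the following statement, which together with Lemma 9 gives Theorem 1.

**Theorem 13.** *Let the parameters be as in Section 2.2. Suppose that a system of arity $r$ is respected by a $K$-expanding family. Then no local encoding of it has a depth $d$ refutation of size at most $S=2^{K^{c/d}}$, even with pigeonhole axioms.*

**Step 1:** We attach a measurement to each node of a circuit, and show that the order of measurements hardly matters.

**Step 2:** We turn the outcomes into a smooth local distribution.

**Step 3:** We apply Theorem 6 to the circuit of a refutation.

### 5.1 Measuring a gate

An *elementary measurement* is a pair of self-adjoint operators $R^0,R^1$ with $(R^0)^2+(R^1)^2=1$. A sequence of them gives the outcomes $b_1,\dots,b_k$ with probability
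$$\|R_k^{b_k}\cdots R_1^{b_1}\Omega\|^2.$$
These numbers sum to 1. Omitting the last measurement does not change the law of the others.

We define measurements at position $0$ by induction on height. To *measure an atom* $f$, apply the pair $1-X_f,\ X_f$.

Let $g$ be a gate. Measure each of its input nodes once, and compute the OR of its input literals. For a sequence $b$ of elementary outcomes, let $R_b$ be the corresponding product of operators. Put
$$A_g=\sum_b\pm R_b^*R_b,\qquad Y_g=\mathcal T(A_g),$$
where the sign is $+$ exactly when the OR is true. Since $\sum_bR_b^*R_b=1$, we have $\|A_g\|\le1$. A *coin of $g$* is the elementary measurement
$$R^0=\sqrt{\tfrac12(1-Y_g/3)},\qquad R^1=\sqrt{\tfrac12(1+Y_g/3)}.$$
To *measure $g$*, toss $N$ coins of $g$ and take the majority.

By induction, all these operators are home operators. To measure at position $w$, replace each operator $R$ by $R(w)$.

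**Lemma 14.** *Let $R$ and $R'$ be operators of elementary measurements for nodes of heights $h$ and $h'$, at any positions. Then $\|R\|_*\le2$ and $|[R,R']|\le2^{7N(h+h')}\nu$.*

*Proof.* Lemma 11 covers atoms. For a gate $g$, Lemma 12 gives $\|Y_g\|_*\le2$. So the series
$$R=2^{-1/2}\sum_{k\ge0}\binom{1/2}k\big(\pm Y_g(w)/3\big)^k$$
converges in $\|\cdot\|_*$, and its sum has norm at most 2.

For the commutator we use induction on $h+h'$, and may assume $h>0$. By (2),
$$|[Y_g(w)^k,R']|\le k2^{k-1}|[Y_g(w),R']|.$$
Summing the series gives $|[R,R']|\le|[Y_g(w),R']|$. The operator $Y_g(w)$ is an average of weak limits of operators $A_g(w')$, so this is at most $\sup_{w'}|[A_g(w'),R']|$.

Finally, $A_g(w')$ is a signed sum of at most $2^{2N}$ products. Each product has at most $4N$ factors, all belonging to nodes of smaller height. By (2), the bound grows by a factor of at most $2^{2N}\cdot4N\cdot2^{4N}\le2^{7N}$. ∎

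**Lemma 15.** *Reordering a sequence of at most $N^5$ elementary measurements changes the joint law of their outcomes by at most $\xi=\exp(-K^{1/6})$ in total variation.*

*Proof.* Let $k\le N^5\le K^{1/10}$ be the length. At most $k^2$ adjacent transpositions are needed. By (2) and Lemma 14, each changes the vector belonging to an outcome by at most $2^k2^{56NM^2}\nu$. These vectors have norm at most 1, and there are $2^k$ outcomes. The total change is at most $2k^24^k2^{56NM^2}\nu\le\xi$. ∎

### 5.2 The local distribution

**Lemma 16.** *Every circuit has a smooth local distribution with the following further property.*

- **(D4)** *Take at most three atoms whose blocks lie in a set $I$ of size at most $r$. Except with probability $2^{-N}$, their values at $0$ are their values on some table in $\mathcal X$ with domain $I\times\{0\}$.*

*Proof.* For a set $H$ of at most $Q$ variables, let $\mu_H$ be the law obtained by measuring them in a uniformly random order. If $H'\subseteq H$, then by Lemma 15 the marginal of $\mu_H$ on $H'$ is within $\xi$ of $\mu_{H'}$.

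We first make the marginals exact. Let $\chi_{H'}$ be the parity character of $H'$, put $\theta=2^{Q+1}\xi$, and define
$$\mu'_H(x)=2^{-|H|}\Big(1+(1-\theta)\sum_{\emptyset\ne H'\subseteq H}\chi_{H'}(x)\,\mathbb E_{\mu_{H'}}\chi_{H'}\Big).$$
These functions sum to 1 and have consistent marginals. Also, $\mu'_H(x)$ is within $2\xi$ of $(1-\theta)\mu_H(x)+\theta2^{-|H|}$. So $\mu'_H$ is nonnegative, and it is within $2^{Q+2}\xi\le2^{-2N}$ of $\mu_H$. We check the four properties for $\mu'$.

**(D1).** Translations and basis permutations act on tables by unitaries that fix $\Omega$. They carry the measurement at a position to the measurement at its image. For basis permutations this uses the second condition in the definition of a home operator. So $\mu$ is invariant, and hence so is $\mu'$.

**(D2).** Here $X_f(w)=X_f$, and measuring the same projection twice gives the same outcome.

**(D4).** Let $V$ be the product of the $C_s$ over $s\in I\times\{0\}$. The vector $V\Omega$ is supported on tables with domain $I\times\{0\}$. By Lemma 11, we may replace each $X_f$ by $V^*\Pi_fV$ at a cost of $O(\nu)$. After this replacement, an outcome that matches no such table has probability zero.

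**(D3).** Measure the inputs of $g$ at $0$, and then toss the $N$ coins of $g$. Let $\psi$ be the normalized vector just before the last coin, for some outcome of the earlier measurements. This coin shows 1 with probability $\frac12+\frac16\langle\psi,Y_g\psi\rangle$. No table in the support of $\psi$ uses a site $(u,e_1)$, so
$$\langle\psi,Y_g\psi\rangle=\mathbb E_{U_1}\langle\psi,A_g(v_1)\psi\rangle.$$
Thus the last coin can be simulated exactly. We measure the inputs of $g$ at $v_1$, and report $\hat g(v_1)$ with probability $2/3$ and its negation otherwise.

Move these new measurements in front of the remaining coins, at a cost of $\xi$. Now repeat with $v_2,\dots,v_N$. At step $i$ no site $(u,e_i)$ has yet been used, so the simulation is again exact.

In the end, the coins are independent noisy reports of $\hat g(v_1),\dots,\hat g(v_N)$. If at most $N/4$ of these values differ from $\hat g(0)$, the expected fraction of coins equal to $\hat g(0)$ is at least $7/12$. By Hoeffding's inequality, the majority then differs from $\hat g(0)$ with probability at most $e^{-N/72}$. The errors add up to at most
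$$e^{-N/72}+(N+2)\xi+2^{1-2N}\le2^{-p}.\qquad∎$$

### 5.3 Evaluating a refutation

*Proof of Theorem 13.* Suppose that there is a refutation of depth $d$ and size at most $S$. We may assume that it has at least two lines. We attach a literal $[A]$ to each subformula $A$.

- A variable of the encoding gets its atom. The constant $0$, and any other variable, gets the constant atom $0$.
- $[\neg A]=\neg[A]$.
- If $A$ is a disjunction, merge it into $A_1\vee\dots\vee A_k$, where no $A_i$ is a disjunction. Then $[A]$ is the root of a tree over $[A_1],\dots,[A_k]$.

We add three kinds of auxiliary nodes.

- A tree over the negations of all the lines, in order.
- For each pigeonhole axiom, a tree with root $O_{ij}$ over $[P_{1j}],\dots,[P_{ij}]$ for each $i\ge2$ and each $j$. We set $O_{1j}=[P_{1j}]$ and $O_{0j}=0$.
- For each clause used, atoms on its set $I$ for the disjunctions of its initial segments.

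This circuit has at most $S^3$ gates, of level at most $d+1$. Take the distribution of Lemma 16. All values below are at position $0$. By Theorem 6, a decision tree of depth at most $Q$ finds a faulty gate with probability at most $\zeta=S^{-97}$.

We use two searches, each of $O(M)$ queries. From a true root we can walk down to a true leaf, or else find a fault. From a true leaf we can walk up to a true root, or else find a fault.

*Disjunctions.* Suppose $[A\vee A']\ne[A]\vee[A']$. The leaves for $A\vee A'$ are those for $A$ followed by those for $A'$, so the two searches find a fault. This event therefore has probability at most $\zeta$.

*Clauses.* Suppose that a clause of the encoding evaluates to 0. The clause holds on every table of $\mathcal X$ with domain $I\times\{0\}$. So binary search over the atoms for its initial segments finds either a true literal of the clause or a violation of (D4). A true literal leads to a fault. The probability is at most $\zeta+(S+2)2^{-N}\le2\zeta$.

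*Pigeonhole axioms.* Let $F$ be the event that a given axiom evaluates to 0, and fix a pigeon $i$. On $F$, the searches find a fault or a hole $j$ with $[P_{ij}]=O_{ij}=1$. If also $O_{i-1,j}=1$, they find a fault or a colliding pigeon $i'<i$, and a collision leads to a fault. Therefore
$$\Pr[F]\le\zeta+\sum_j\Pr[F,\ O_{ij}=1,\ O_{i-1,j}=0].$$
Similarly, $\Pr[O_{i-1,j}=1,\ O_{ij}=0]\le\zeta$. Hence
$$\Pr[F]\le(k+1)\zeta+\sum_j\big(\Pr[F,\ O_{ij}=1]-\Pr[F,\ O_{i-1,j}=1]\big).$$
Summing over the $k+1$ pigeons gives $(k+1)\Pr[F]\le(k+1)^2\zeta+k\Pr[F]$. So $\Pr[F]\le S^2\zeta$.

*The first false line.* By (D4), the last line is false except with probability $2^{-N}$. When it is false, follow the pointer in the tree over the negated lines. Inspect the paths to the last line, to the line reached, and to the premises of that line. As in (a) and (b) of Section 3.1, we find either a fault or a false line whose premises are all true.

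If this line comes from a Frege rule, then by soundness one of the constantly many disjunctions displayed in the rule is evaluated wrongly. Otherwise it is a false clause or a false pigeonhole axiom. The union bound gives
$$1\le2^{-N}+\zeta+S\zeta+2S\zeta+S^3\zeta,$$
which is a contradiction. ∎

### 5.4 Proofs of the main results

*Proof of Theorem 1.* Take $K=\lfloor(n/60)^{1/(r+1)}\rfloor$ and $c_r=c/(r+2)$. For large $n$ we have $K\ge n^{1/(r+2)}$, and the assumptions of Section 2.2 hold.

The variables and clauses of a refutation of size at most $S$ involve at most $2rS\le2^K$ blocks. Discard all other blocks and the constraints that involve them. The clauses used still form a local encoding of the remaining system. Lemma 9 and Theorem 13 now give a contradiction. ∎

*Proof of Corollary 2.* Each entry of $XY=B$ is a constraint on one row and one column. Up to sign, its matrix is the $2^n\times2^n$ Hadamard matrix, which has norm $2^{n/2}$. So its discrepancy is at most $2^{-n/2}$. ∎

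*Proof of Corollary 3.* The generalized inner product of $r$ blocks of $n$ bits has discrepancy $2^{-\Omega(n/4^r)}$ [BNS92], and the functional encoding is local. ∎

*Proof of Corollary 4.* In the first system, the expected number of solutions is $2^{4n^2-\binom{4n}2}=o(1)$. The kernel of $A_{uv}$ has expected size at most 2, so with probability $1-o(1)$ all the matrices have rank at least $n/2$. A bilinear form of rank $\rho$ has discrepancy at most $2^{-\rho/2}$.

In the second system, the expected number of cliques is at most $2^{3n^2-\binom{3n}2}=o(1)$. Let $f$ be the $\pm1$ adjacency matrix, with $-1$ on the diagonal. Closed walks on four distinct vertices contribute zero in expectation, so $\mathbb E\operatorname{tr}f^4=O(2^{3n})$. Hence $\|f\|\le2^{4n/5}$ with probability $1-o(1)$, and then the discrepancy is at most $2^{-n/5}$. ∎

## A Proofs from Section 4

*Proof of Lemma 9.* Put
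$$q=K^r,\qquad\eta=2^{-60Kq},\qquad\delta=2^{-10q}.$$
An *instance* of a constraint $f_e$ is a set of sites consisting of one copy of each block of $e$. Any $K$ sites contain at most $q$ instances.

**Small bias.** Give all sites independent uniform values. The product of the constraint values over any nonempty finite set of distinct instances has expectation at most $\eta$ in absolute value. To see this, choose an instance in the set that is maximal under inclusion, and fix the sites outside it. Every other instance misses one of its sites, so the definition of discrepancy applies.

**Bad tables.** Let $\alpha$ be a table with free sites $s\ne s'$.

- Let $G_s(a)$ be the product of $1+f$ over the instances inside $\operatorname{dom}\alpha\cup\{s\}$ that contain $s$, when $s$ has value $a$.
- Let $G_{ss'}(a,b)$ be the analogous product over the instances inside $\operatorname{dom}\alpha\cup\{s,s'\}$ that contain both sites.

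Call $\alpha$ *bad* in either of the following cases.

- $|\alpha|\le K-1$ and $|\mathbb E_aG_s(a)-1|>\delta$ for some $s$.
- $|\alpha|\le K-2$ and, for some $s,s'$, the matrix with entries $(G_{ss'}(a,b)-1)/|\Sigma|$ has norm greater than $\delta$.

These conditions depend only on the blocks of $s$ and $s'$.

Let $\alpha$ be uniform on a fixed domain. Using two free copies of the block of $s$, the expectation of $(\mathbb E_aG_s-1)^2$ expands into at most $4^q$ nonempty products of distinct instances. So it is at most $4^q\eta$.

The fourth power of the norm of a matrix $A$ is at most $\operatorname{tr}(AA^TAA^T)$. For the matrix above, this trace expands in the same way, using four distinct free sites. Its expectation is at most $16^q\eta$. By Markov's inequality, $\alpha$ is bad with probability at most
$$\beta=2m^216^q\eta/\delta^4.$$

**Safe tables.** Set $\Psi(\alpha)=0$ if $|\alpha|=K$. For smaller tables set
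$$\Psi(\alpha)=\mathbf 1[\alpha\text{ is bad}]+\frac1\delta\sum_{u\le m}\mathbb E_a\,\Psi(\alpha\cup\{s_u\mapsto a\}),$$
where $s_u$ is any free copy of block $u$. Call $\alpha$ *safe* if $\Psi(\alpha)<1$.

A safe table is not bad. If it has size less than $K$, then at most a $\delta$ fraction of its extensions to any given site are unsafe. Since $m\le2^K\le2^q$,
$$\Psi(\emptyset)\le K(m/\delta)^K\beta\le2^{59Kq}\eta<1.$$

Let $\mathcal X$ consist of the tables of size at most $K$ that respect the system and all of whose restrictions, including the table itself, are safe. It contains the empty table and satisfies condition 1 of Definition 8.

**Extensions.** Let $\alpha\in\mathcal X$ with $|\alpha|<K$, and let $G_s$ have $q_s$ factors. The fraction of values at $s$ that respect the system is $2^{-q_s}\mathbb E_aG_s=2^{-q_s}(1\pm\delta)$. At most a $2^K\delta$ fraction of all values create an unsafe restriction. Hence
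$$|L_s(\alpha)|=2^{-q_s}|\Sigma|\,(1\pm2^{-7q}).\tag{3}$$
This proves condition 2.

**Expansion.** Let $|\alpha|\le K-2$, let $L$ and $L'$ be as in condition 3, and let $G_{ss'}$ have $k$ factors. Apply (3) to $\alpha$ and to its extensions by one site. It shows that all degrees in $L$ are $2^{-k}|L'|(1\pm3\cdot2^{-7q})$, and that all degrees in $L'$ are $2^{-k}|L|(1\pm3\cdot2^{-7q})$.

The adjacency matrix is the restriction of $2^{-k}G_{ss'}$ to $L\times L'$, with the pairs that create an unsafe restriction deleted. At most $2^K\delta|\Sigma|$ entries are deleted from any row or column, so the deleted part has norm at most $2^K\delta|\Sigma|$. Since $\alpha$ is not bad, the adjacency matrix is within $(1+2^K)\delta|\Sigma|$ of the constant matrix $2^{-k}$.

Divide by $2^{-k}\sqrt{|L||L'|}$, which is at least $2^{-q-1}|\Sigma|$. The result is within $2^{-6q}$ of the constant matrix $1/\sqrt{|L||L'|}$. Normalizing by the true degrees instead changes it by $O(2^{-7q})$. The total is less than $2^{-K}$, which proves condition 3. ∎
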